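# Biharmonic hypersurfaces of spheres have constant mean curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Balmuş–Montaldo–Oniciuc conjecture for hypersurfaces: in every dimension, a biharmonic hypersurface of a round sphere has constant mean curvature. More generally, a nondegenerate hypersurface of a space form of any signature has constant mean curvature if its mean curvature vector is an eigenvector of the Laplacian. The proof is local and algebraic.

## 1. Introduction

Let $M^n$ be a nondegenerate hypersurface in a pseudo-Riemannian manifold of constant curvature $c$. Let $\mathbf H$ be its mean curvature vector, and let $\Delta=\operatorname{tr}\nabla^2$ be the rough Laplacian of the pulled-back ambient tangent bundle. We study the equation
$$\Delta\mathbf H+\mu\mathbf H=0,\qquad \mu\in\mathbb R. \tag{1}$$
The hypersurface is *biharmonic* exactly when (1) holds with $\mu=nc$.

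Balmuş, Montaldo and Oniciuc [3] conjectured in 2008 that biharmonic submanifolds of spheres have constant mean curvature (CMC). For hypersurfaces of $\mathbb S^{n+1}$, the best previous results are the following.

- The conjecture holds for $n=2$ (Caddeo–Montaldo–Oniciuc [7]), $n=3$ (Balmuş–Montaldo–Oniciuc [4]), $n=4$ (Guan–Li–Vrancken [10]) and $n=5$ (Fu–Hong–Zhan [9]).
- It holds in all dimensions under extra hypotheses, such as at most three distinct principal curvatures [1], or compactness and constant scalar curvature [12].
- In 2026, Fu–Hong–Yang [8] and Wang [13] proved that biharmonic hypersurfaces of Riemannian space forms with $c\le0$ are minimal. The Euclidean case was also proved by Abraham; see [8]. In the unit sphere their methods give a bound: a non-CMC biharmonic hypersurface must satisfy $H^2<4(n-1)/(n(n+8))$ [8]. The conjecture itself is recorded as open in [8].

For general $\mu$ in Riemannian signature, Wang [13] proves minimality when $\mu\le0$, and a similar bound when $\mu>0$. In pseudo-Euclidean spaces, Arvanitoyeorgos and Kaimakamis [2] conjectured that (1) implies CMC. This was known in low dimensions or under restrictions on the shape operator; see [14] and its references.

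We remove all these restrictions.

**Theorem A.** *Let $M^n$ be a connected smooth nondegenerate hypersurface in a pseudo-Riemannian manifold of constant curvature, of any dimension and signature. If (1) holds for some constant $\mu$, then $M$ has constant mean curvature.*

No completeness is assumed, and the shape operator $A$ need not be diagonalizable. Theorem A contains the Arvanitoyeorgos–Kaimakamis conjecture. Combined with equation (10) below and the Gauss equation, it also gives the following.

**Corollary (the BMO conjecture for hypersurfaces).** *Every connected biharmonic hypersurface of $\mathbb S^{n+1}$ has constant mean curvature $H$. If it is not minimal, then $|A|^2=n$, and its scalar curvature is the constant $n(n-2)+n^2H^2$.*

We do not address higher codimension, or the separate problem of classifying CMC hypersurfaces with $|A|^2=n$.

**Method.** The starting point is an idea of Brozos-Vázquez and Mojón-Álvarez [6, §5], used there for the weighted Einstein equations. When a gradient is an eigenvector of a Codazzi tensor, the eigenvalues, real or not, obey a closed polynomial ODE along the gradient lines. The remaining equations and their successive derivatives generate a polynomial ideal, and one excludes solutions by studying its zero set. In [6] this is done in dimension four with a Gröbner basis. We also follow their division into null and non-null gradients.

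Here the number of variables is unbounded, so we replace elimination by a study of the zero set at infinity. The relevant system is
$$\lambda_j'=(\lambda_j-\kappa)\omega_j,\qquad \omega_j'=\omega_j^2+\kappa\lambda_j+c\quad(1\le j\le m),\qquad \kappa=-\tfrac13\sum_j\lambda_j, \tag{2}$$
$$\kappa''-\Big(\sum_j\omega_j\Big)\kappa'=\Big(\kappa^2+\sum_j\lambda_j^2-\mu\Big)\kappa. \tag{3}$$
In Riemannian signature this system is known [11, 9, 8, 13]. Our main step is the following result.

**Theorem B.** *For all $m\ge1$ and $c,\mu\in\mathbb C$, the function $\kappa$ is constant along every complex-valued solution of (2)–(3).*

Section 2 shows that $\kappa$ cannot have a pole, which excludes solutions lying on algebraic curves. Sections 3 and 4 show that the only other possibility is a solution that is Zariski dense in a surface, and exclude it. Section 5 deduces Theorem A.

## 2. The function κ has no poles

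Write $z=(\lambda,\omega)\in\mathbb C^{2m}$ and regard $\kappa$ as a linear form in $z$. Let $X$ be the polynomial vector field (2). Along its trajectories, $-3\kappa'=\sum(\lambda_j-\kappa)\omega_j$. Differentiating once more shows, as in [8], that (3) is equivalent to $\Phi=0$, where
$$\Phi=2\sum_j(\lambda_j-\kappa)\omega_j^2-\frac23\Big(\sum_j\omega_j\Big)\sum_j(\lambda_j-\kappa)\omega_j+\kappa\Big(6\kappa^2+4\sum_j\lambda_j^2-3\mu-(m+3)c\Big).$$
Let $X_0$ and $\Phi_0$ be the quadratic part of $X$ and the cubic part of $\Phi$. They describe the system with $c=\mu=0$.

Trajectories of $X$ are analytic. Thus a *solution* will mean a holomorphic germ of a trajectory of $X$ on which $\Phi$ vanishes. Its Zariski closure $V\subset\mathbb C^{2m}$ is irreducible, invariant under $X$, and contained in $\{\Phi=0\}$.

**Lemma 1.** *Suppose that $X_0(z)=\sigma z$, and that $\sigma=0$ or $\Phi_0(z)=0$. Then $\kappa(z)=0$.*

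*Proof.* Write $z=(a,b)$ and suppose that $k=\kappa(z)\neq0$.

If $\sigma=0$, then $(a_j-k)b_j=0$ and $b_j^2+ka_j=0$. Hence $a_j\in\{0,k\}$, which contradicts $\sum a_j=-3k$.

Otherwise rescale $z$ so that $\sigma=-1$. Then $z/t$ solves (2)–(3) with $c=\mu=0$, which means
$$-a_j=(a_j-k)b_j,\qquad -b_j=b_j^2+ka_j,\qquad 2+\sum b_j=k^2+\sum a_j^2.$$
The first two equations give $(b_j+1)(a_j^2+b_j^2)=0$. If $b_j=-1$, the first gives $k=0$. So $a_j^2=-b_j^2$ for all $j$.

Summing the second equation now gives $\sum b_j=\sum a_j^2+3k^2$, and the third yields $k^2=-1$. Thus $a_j=\pm kb_j$, and the second equation leaves only $(a_j,b_j)=(0,0)$ or $(2k,-2)$. This again contradicts $\sum a_j=-3k$. ∎

The next lemma is a leading-order analysis in the tradition of Kovalevskaya and Painlevé.

**Lemma 2.** *Equip $\mathbb C((x))$ with a derivation $f'=g\,x\,df/dx$, where $0\ne g\in\mathbb C((x))$. If $\lambda_j,\omega_j\in\mathbb C((x))$ satisfy (2)–(3), then $\kappa$ has no pole.*

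*Proof.* Suppose that $\kappa$ has a pole.

First assume $\operatorname{ord}g\ge0$, so that differentiation does not increase pole orders. Let $d>0$ be the largest pole order among the $\lambda_j,\omega_j$, and let $(a,b)\neq0$ be the coefficient of $x^{-d}$ in $z$. Then $X_0(a,b)=0$. Lemma 1 gives $\kappa(a,b)=0$, and hence $b=0$. Choose $j$ with $a_j\ne0$. Then $\omega_j=\lambda_j'/(\lambda_j-\kappa)$ has no pole, so neither does $\kappa\lambda_j=\omega_j'-\omega_j^2-c$. This is impossible, since both factors have poles.

Now assume $\operatorname{ord}g=-e<0$. The primitive $t=\int dx/(xg)$ without constant term has order $e$ and satisfies $t'=1$. So we may work in $\mathbb C((t^{1/e}))$ with the derivation $d/dt$. We measure orders in $t$, and $o(t^\rho)$ denotes a series of order greater than $\rho$. Write
$$\kappa=kt^{-s}+o(t^{-s}),\qquad k\ne0,\quad s>0.$$
Let $d\ge s$ be the largest pole order among the $\lambda_j,\omega_j$.

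*Case 1: $d>1$.* Since $d+1<2d$, the coefficient $(a,b)\neq0$ of $t^{-d}$ satisfies $X_0(a,b)=0$. As before, $\sum a_j=0$, $b=0$ and $s<d$. Whenever $a_j\ne0$, (2) gives successively
$$\omega_j=-d\,t^{-1}+o(t^{-1}),\qquad \kappa\lambda_j=d(1-d)t^{-2}+o(t^{-2}).$$
So all the nonzero $a_j$ equal $d(1-d)/k$. This contradicts $\sum a_j=0$.

In the remaining cases $d\le 1$. Let $(a,b)$ be the coefficient of $t^{-1}$ in $z$. Then $X_0(a,b)=-(a,b)$ and $\Phi_0(a,b)=0$.

*Case 2: $d\le 1$ and $s=1$.* This contradicts Lemma 1.

*Case 3: $d\le1$ and $s<1$.* Here $a_j(b_j+1)=b_j(b_j+1)=0$. Put
$$I=\{j:b_j=-1\},\qquad r=|I|,\qquad P=\sum_{j\in I}a_j^2.$$

For $j\notin I$ we have $a_j=b_j=0$, and the pair $(\lambda_j,\omega_j)$ has no pole. Indeed, if its pole order were $d_j\in(0,1)$, its derivative would have pole order $d_j+1$. But the right sides of (2) have pole order at most $d_j+\max(d_j,s)<d_j+1$.

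For $j\in I$, write $\lambda_j=a_j/t+\alpha_j$ and $\omega_j=-1/t+\beta_j$, with $\alpha_j,\beta_j=o(t^{-1})$. Then (2) becomes
$$\beta_j'+\Big(\frac2t-\beta_j\Big)\beta_j=\kappa\lambda_j+c,\qquad 
\alpha_j'+\Big(\frac1t-\beta_j\Big)\alpha_j=\frac{a_j\beta_j+\kappa}{t}-\kappa\beta_j .$$
If $f$ has leading term $f_0t^\rho$ with $\rho>-1$, and $p\in\{1,2\}$, then $f'+(p/t-\beta_j)f$ has the nonzero leading term $(\rho+p)f_0t^{\rho-1}$. Therefore
$$\beta_j=\frac{ka_j}{2-s}\,t^{-s}+o(t^{-s}),\qquad 
\alpha_j=\frac{k}{1-s}\Big(1+\frac{a_j^2}{2-s}\Big)t^{-s}+o(t^{-s}).$$
The coefficient of $t^{-s}$ in $\sum\lambda_j=-3\kappa$ gives
$$P=-(2-s)\big(r+3(1-s)\big).$$
The coefficient of $t^{-s-2}$ in (3) gives
$$P=s(s+1)-rs.$$
Subtracting, we obtain
$$s(s+1)+2r(1-s)+3(2-s)(1-s)=0.$$
This is impossible for $0<s<1$. ∎

**Corollary 3.** *If the Zariski closure $V$ of a solution has dimension at most one, then $\kappa$ is constant.*

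*Proof.* Otherwise $V$ is a curve, and $\kappa$ has a pole at some point of its smooth projective model. The field $\mathbb C(V)=\mathbb C(\lambda_j,\omega_j)$ is closed under $d/dt$. If $x\in\mathbb C(V)$ is a local parameter at the pole, then $d/dt=x'\,d/dx$ on this field. Expanding in $x$ contradicts Lemma 2. ∎

## 3. Invariant surfaces at infinity

**Lemma 4.** *Let $Y\subset\{\Phi_0=0\}$ be an irreducible algebraic cone of dimension at most two that is invariant under $X_0$. Then $\kappa=0$ on $Y$.*

*Proof.* Suppose not. By Lemma 1, $Y$ is not a line, so $\dim Y=2$. All functions below are restricted to $Y$. The rational functions of degree zero form the function field $K$ of the curve $\mathbb PY$, and $\delta=\kappa^{-1}X_0$ is a derivation of $K$. Put $u_j^\pm=\omega_j\pm i\lambda_j$. Then
$$X_0u_j^\pm=(\omega_j\mp i\kappa)u_j^\pm. \tag{4}$$
Call $j$ *active* if $(\lambda_j,\omega_j)\not\equiv(0,0)$.

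*Step 1: there is a nonzero $f\in K$ with $\delta f=2if$.*

If $u_j^+u_j^-\not\equiv0$ for some $j$, take $f=u_j^-/u_j^+$. Otherwise each active $j$ has a type $\pm$, defined by $\omega_j=\pm i\lambda_j$, and (4) gives
$$X_0(1/\omega_j)=-1\pm i\kappa/\omega_j.$$
Suppose that each type contains indices $j,l$ with $\omega_j\not\equiv\omega_l$. The corresponding differences $F_\pm=1/\omega_j-1/\omega_l$ satisfy $X_0F_\pm=\pm i\kappa F_\pm$, and we take $f=F_+/F_-$.

In the remaining case, one type, say $+$, has at most one distinct function $\omega_j$. Call it $\omega_*$. If type $+$ is empty, let $\omega_*$ be any active $\omega_j$. The set $Y\cap\{\omega_*=0\}$ is a nonempty finite union of lines, and it is invariant by (4). So it contains a point $z\ne0$ with $X_0(z)=\sigma z$. By Lemma 1, $\kappa(z)=0$.

At $z$ we therefore have $\omega_j^2=\sigma\omega_j$ and $\omega_j=-i\lambda_j$ for all $j$. Thus $\omega_j\in\{0,\sigma\}$ and $\sum\omega_j=0$. This forces $z=0$, so the remaining case does not occur.

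*Step 2: analysis at a zero of $f$.*

The function $f$ is nonconstant, so it has a zero on the smooth projective model of $\mathbb PY$. In a local parameter $x$ there, write $\delta=g\,x\,d/dx$. Since $\delta f/f=2i$, the series $g$ is a unit. Consequently, for $0\ne F\in K$, the quotient $\delta F/F$ is regular at $x=0$, and it vanishes there if and only if $\operatorname{ord}F=0$.

Put $\hat z=(\hat\lambda,\hat\omega)=z/\kappa$ and $h=X_0\kappa/\kappa^2$. The homogeneous system becomes
$$\delta\hat z=X_0(\hat z)-h\hat z,\qquad 
\delta h+2h^2-h\sum\hat\omega_j=1+\sum\hat\lambda_j^2. \tag{5}$$
For active $j$, at least one of the functions $u_j^\pm/\kappa$ is nonzero. By (4), its logarithmic $\delta$-derivative is $\hat\omega_j\mp i-h$. Hence $\hat\omega_j-h$ is regular.

Suppose that $h$ is regular. Then $\hat\omega_j$ is regular, and so is $\hat\lambda_j=\delta\hat\omega_j-\hat\omega_j^2+h\hat\omega_j$. Evaluating (5) at $x=0$ gives a point $z_0=\hat z(0)\in Y$ with $X_0(z_0)=h(0)z_0$ and $\kappa(z_0)=1$. This contradicts Lemma 1.

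Suppose that $h$ has a pole, and let $j$ be active. Then $\hat\omega_j/h\to1$ as $x\to 0$. Either one of $u_j^\pm$ vanishes identically, or $u_j^-/u_j^+$ has logarithmic derivative $2i$ and hence nonzero order. In both cases
$$\frac{\lambda_j^2}{\omega_j^2}=-\Big(\frac{u_j^+-u_j^-}{u_j^++u_j^-}\Big)^2\longrightarrow-1.$$
Let $r$ be the number of active indices. Dividing the second equation of (5) by $h^2$ and letting $x\to0$ gives $2-r=-r$, a contradiction. ∎

**Lemma 5 (balancing).** *Let $V$ be the Zariski closure of a solution, with $\dim V=2$. Suppose that $z_\nu\in V$, $\epsilon_\nu\to0$ and $\epsilon_\nu z_\nu\to(a,b)$. Then*
$$\sum_{j:\,b_j=\beta}a_j=0\qquad\text{for every }\beta\in\mathbb C. \tag{6}$$
*In particular, $\sum_j a_j=0$.*

*Proof.* Let $Z$ be the common zero set of the top-degree parts of the polynomials vanishing on $V$. It is the cone over the part at infinity of the projective closure of $V$. It has dimension two, contains $(a,b)$, and lies in $\{\Phi_0=0\}$.

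If $F$ vanishes on $V$, so does $XF$. Moreover, $X_0(F_{\rm top})$ is either zero or $(XF)_{\rm top}$. Thus $Z$ is invariant under $X_0$, and hence so is each of its irreducible components. By Lemma 4, $\kappa=0$ on $Z$.

The trajectory of $X_0$ through $(a,b)$ is therefore
$$\lambda_j=\frac{a_j}{1-b_jt},\qquad \omega_j=\frac{b_j}{1-b_jt},$$
and $\sum\lambda_j=0$ along it. The functions $1/(1-\beta t)$ for distinct $\beta$ are linearly independent, so (6) follows. ∎

## 4. Proof of Theorem B

### 4.1. A curve and an arrangement of lines

We use a complex version of the profile-curve description of such hypersurfaces; compare [5, 13].

For $c\ne0$, let $Q=\{p\in\mathbb C^3:p\cdot p=1/c\}$, with the standard complex bilinear metric. For $c=0$, let $Q=\{p_3=1\}$, with metric $dp_1^2+dp_2^2$. Let $J$ be rotation through a right angle in the tangent planes of $Q$; for $c\neq0$ this is $Jv=\sqrt c\,p\times v$. The unit tangent bundle
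$$\mathcal F=\{(p,T):T\in T_pQ,\ T\cdot T=1\}$$
is an irreducible threefold. The group $G=SO(3,\mathbb C)$, or $G=SO(2,\mathbb C)\ltimes\mathbb C^2$ when $c=0$, acts simply transitively on it.

Given nonzero linear forms $\ell_1,\dots,\ell_m$ on $\mathbb C^3$, define a rational map $\Psi:\mathcal F\dashrightarrow\mathbb C^{2m}$ by
$$\lambda_j=-\frac{\ell_j(JT)}{\ell_j(p)},\qquad \omega_j=-\frac{\ell_j(T)}{\ell_j(p)}. \tag{7}$$

Let $z(t)$ be a solution and fix $(p_0,T_0)\in\mathcal F$. Since $p_0,T_0,JT_0$ is a basis of $\mathbb C^3$, we can choose the forms so that $\ell_j(p_0)\ne0$ and $z(0)=\Psi(p_0,T_0)$. Using the function $\kappa(t)$ of the solution, solve the Frenet equations
$$p'=T,\qquad T'=\kappa JT-cp,\qquad (JT)'=-\kappa T$$
with initial value $(p_0,T_0)$. The functions (7) then satisfy the differential equations in (2) with this prescribed $\kappa(t)$. By uniqueness, $z(t)=\Psi(p(t),T(t))$.

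We use the following terminology.

- A point of $\mathbb{CP}^2$ is *finite* if it is represented by a point of $Q$, and *ideal* otherwise. The ideal points form a conic if $c\neq0$ and a line if $c=0$.
- $\mathcal L$ is the set of distinct projective lines $L_j=\{\ell_j=0\}$. When $c=0$ we omit the ideal line, whose indices have $\lambda_j=\omega_j=0$.
- A line is *isotropic* if its tangent vectors in $Q$ are null. For $c\ne0$, these are the tangents to the conic.
- A *vertex* is a finite point on at least two lines of $\mathcal L$.
- $\mathcal L$ is *symmetric* if a positive-dimensional algebraic subgroup of $G$ preserves each of its lines.

For $c\ne0$ write $\ell_j(p)=n_j\cdot p$. For $c=0$ let $n_j$ be the gradient of $\ell_j|_Q$. Expanding in an orthonormal basis gives
$$\lambda_j\lambda_l+\omega_j\omega_l+c=\frac{n_j\cdot n_l}{\ell_j(p)\ell_l(p)}. \tag{8}$$
A line $L_j\in\mathcal L$ is isotropic exactly when $n_j\cdot n_j=0$.

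**Lemma 6.** *The Zariski closure $V$ of a solution has dimension at most two. If its initial value is given by (7) with $\mathcal L$ symmetric, then $\kappa$ is constant.*

*Proof.* We may assume $\mathcal L\neq\emptyset$, since otherwise $z=0$. The Zariski closure $O$ of the image of $\Psi$ is irreducible and has dimension at most three. If $\mathcal L$ is symmetric, then $\Psi$ is constant on the orbits of the subgroup, so $\dim O\le2$. We have $V\subset O\cap\{\Phi=0\}$. By Corollary 3, it suffices to show that $\Phi\circ\Psi\not\equiv0$.

Choose $p_*\in Q$ on exactly one line $L=\{\ell=0\}$ of $\mathcal L$, and let $r$ be the number of indices with $L_j=L$. Let $(p,T)\to(p_*,T_*)$ in $\mathcal F$. Then $\ell(p)\Psi(p,T)$ tends to a point with $r$ pairs equal to $(a,b)=-(\ell(JT_*),\ell(T_*))$ and all other pairs zero. Hence
$$\ell(p)^3\,\Phi(\Psi(p,T))\longrightarrow\frac{2r}9\,a\big[(9-r^2)b^2-r(r+6)a^2\big].$$
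If $L$ is not isotropic, choose $T_*$ with $b=0$ and $a\ne0$. If $L$ is isotropic, then $b^2=-a^2\ne0$ and the bracket equals $-(9+6r)a^2$. In either case the limit is nonzero. ∎

### 4.2. Restrictions on the arrangement

Suppose from now on that $\kappa$ is nonconstant along a solution. By Corollary 3 and Lemma 6, $\dim V=2$ and $\mathcal L$ is not symmetric.

The curve $p(t)$ is Zariski dense in $Q$. Otherwise $(p(t),T(t))$ would lie in the closure of the set of unit tangent vectors of an algebraic curve, giving $\dim V\le1$. Thus the Zariski closure of $(p(t),T(t))$ in $\mathcal F$ dominates $Q$. By Chevalley's theorem, there is a nonempty Zariski open set $U\subset Q$, disjoint from the lines, such that
$$\text{for every }p\in U\text{ there is a unit vector }T\in T_pQ\text{ with }\Psi(p,T)\in V. \tag{9}$$
The set $U$ is dense in the usual topology. Below, $\|\cdot\|$ is the Hermitian norm, so $T\cdot T=1$ implies $\|T\|\ge1$. We pass to subsequences without comment.

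**Lemma 7.** *No non-isotropic line of $\mathcal L$ contains a vertex.*

*Proof.* Suppose that $p_*\in Q$ represents such a vertex, and put $I=\{j:\ell_j(p_*)=0\}$. Choose $v\in T_{p_*}Q$ with $\ell_j(v)\neq0$ for all $j\in I$ and
$$\sum_{j\in I}\frac{\ell_j(Jv)}{\ell_j(v)}\ne0.$$
This is possible. As $v$ approaches the direction of the non-isotropic line, the terms belonging to that line are equal and unbounded, while the other terms stay bounded.

Choose $p_\nu=p_*+\epsilon_\nu(v+o(1))\in U$ with $\epsilon_\nu\to0$, and $T_\nu$ as in (9), with $T_\nu/\|T_\nu\|\to w\ne0$. Then $\epsilon_\nu\|T_\nu\|^{-1}\Psi(p_\nu,T_\nu)\to(a,b)$, where
$$(a_j,b_j)=-\frac{(\ell_j(Jw),\ell_j(w))}{\ell_j(v)}\quad(j\in I),\qquad (a_j,b_j)=0\quad(j\notin I).$$

If $w$ is parallel to $v$, then $\sum a_j\ne0$, contrary to Lemma 5. Otherwise, distinct lines through $p_*$ give distinct values of $b_j$, while indices of the same line give the same $a_j$. So (6) forces $\ell_j(Jw)=0$ for every $j\in I$. Two of these forms are independent on $T_{p_*}Q$. Hence $Jw=0$, a contradiction. ∎

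This already proves Theorem B for real solutions with $c>0$, the case needed for the BMO conjecture. In that case all lines are real and non-isotropic, any two of them meet at a vertex, and a single line is symmetric. We continue with the general case.

**Lemma 8.** *An isotropic line of $\mathcal L$ contains at most one vertex.*

*Proof.* Suppose that $L=\{\ell=0\}$ is isotropic and contains two vertices. Choose $p_*\in Q$ on $L$ and on no other line. The finite points of $L$ are parametrized by $p_*+sv$, $s\in\mathbb C$, where $v$ is null. In particular $Jv=\pm iv$.

Take $p_\nu\to p_*$ in $U$, and $T_\nu$ as in (9), with $T_\nu/\|T_\nu\|\to w\neq0$. Let $y_\nu\in\mathbb C^2$ be the common value at $(p_\nu,T_\nu)$ of the pairs $(\lambda_j,\omega_j)$ with $L_j=L$. All other pairs are $O(\|T_\nu\|)$.

Suppose that $\|y_\nu\|/\|T_\nu\|\to\infty$, and divide $\Psi(p_\nu,T_\nu)$ by $\|y_\nu\|$. In the limit only the pairs belonging to $L$ survive. Their common value $(a,b)\neq0$ satisfies $a^2+b^2=0$ by (8). So $a\neq0$, contrary to Lemma 5.

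Thus $y_\nu/\|T_\nu\|$ is bounded. Since $\ell(p_\nu)\to0$, we get $\ell(w)=0$, and we may normalize $v=w$. As $w$ is null, $\|T_\nu\|\to\infty$. Lemma 5 therefore applies to $(a,b)=\lim\Psi(p_\nu,T_\nu)/\|T_\nu\|$.

For $L_j\ne L$ we have $a_j=\pm ib_j$, with a sign independent of $j$. Moreover, $b_j=1/s_j$ if $L_j$ meets $L$ at $p_*+s_jv$, and $b_j=0$ if they have no finite common point. The two vertices give two distinct nonzero values of $b_j$. At least one of them differs from the value belonging to $L$, and (6) fails for that value. ∎

### 4.3. The remaining arrangements

The following arrangements, and their subsets, are symmetric.

- For $c=0$: a family of parallel lines (use translations), or two intersecting isotropic lines (use rotations).
- For $c\ne0$: the line through two ideal points, together with the tangents at those points (use the torus fixing both points).

Suppose that all lines of $\mathcal L$ are isotropic. If $c\ne0$, any two tangents meet at a finite point and no three are concurrent, so Lemma 8 allows at most two lines. If $c=0$, there are two isotropic directions. If both occur, Lemma 8 allows only one line in each. In every case $\mathcal L$ is symmetric, a contradiction.

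So $\mathcal L$ contains a non-isotropic line $L$. By Lemma 7, every other line meets $L$ at an ideal point. If $c=0$, all lines are then parallel, which is again a contradiction.

Hence $c\neq0$. Write $L=\{n_*\cdot p=0\}$, and let $[e_+],[e_-]$ be its ideal points. Since $\mathcal L$ is not symmetric, it contains a second non-isotropic line $L'$, which we may assume passes through $[e_+]$. The tangent at $[e_-]$ is not in $\mathcal L$, since it would meet $L'$ at a vertex.

**A degeneration.** Write $n_j=\alpha_jn_*+\beta_je_++\gamma_je_-$. We have just shown that $(\alpha_j,\beta_j)\ne(0,0)$. Let $g_\nu\in G$ fix $n_*$ and multiply $e_\pm$ by $\nu^{\pm1}$. After rescaling, $g_\nu n_j$ tends to $e_+$ if $\beta_j\ne0$, and to $n_*$ otherwise. Both limits occur, because of $L'$ and $L$.

Let $\Psi_\nu$ and $\Psi_\infty$ be the maps (7) for the vectors $g_\nu n_j$ and for their limits. Thus $\Psi_\nu=\Psi\circ g_\nu^{-1}$. The limit arrangement is symmetric. It is given by $r$ copies of $n_*$ and $m-r$ copies of $e_+$, with $0<r<m$.

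Put $q(p)=(n_*\cdot n_*)/(n_*\cdot p)^2$. Choose $p_*\in Q$, off both limit lines, with
$$q(p_*)\notin\{\,cm^2/r^2,\ c(m+3)/r\,\}.$$
By (9), there are points $p_\nu\to p_*$ in $g_\nu U$ and unit vectors $T_\nu$ with $\Psi_\nu(p_\nu,T_\nu)\in V$.

**Case 1: $\|T_\nu\|\to\infty$.** Then $T_\nu/\|T_\nu\|$ tends to a nonzero null vector $w$. Let $\theta=\sum_j d\log\ell_j$ at $p_*$, formed with the limit forms. By Lemma 5, $\theta(Jw)=0$. In dimension two, a covector that annihilates a nonzero null vector is itself null. But by (8), $\theta\cdot\theta=r^2q(p_*)-m^2c\ne0$, a contradiction.

**Case 2: $T_\nu\to T_*$.** Then $\Psi_\infty(p_*,T_*)\in V$. The trajectory through this point stays in $V$, so it is a solution. By Lemma 6, $\kappa$ is constant along this new solution.

Denote its pairs belonging to $n_*$ and $e_+$ by $(\lambda_1,\omega_1)$ and $(\lambda_2,\omega_2)$. By (8),
$$\lambda_1^2+\omega_1^2+c=q,\qquad \lambda_1\lambda_2+\omega_1\omega_2+c=0,\qquad \lambda_2^2+\omega_2^2+c=0.$$
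Therefore $(\lambda_1-\lambda_2,\omega_1-\omega_2)=\rho\,(-\omega_2,\lambda_2)$, where $-c\rho^2=q\neq0$. In particular, $\rho'=\omega_1\rho$ and
$$(\lambda_1-\lambda_2)^2=-\rho^2(c+\lambda_2^2).$$
Since $(\lambda_1-\kappa)'=\omega_1(\lambda_1-\kappa)$, there is a constant $C$ with
$$\lambda_1=\kappa+C\rho,\qquad (m-r)\lambda_2=-(r+3)\kappa-rC\rho.$$

If $\rho$ is nonconstant, the equation $(\lambda_1-\lambda_2)^2=-\rho^2(c+\lambda_2^2)$ is a polynomial identity in $\rho$. Its quartic coefficient gives $C=0$. Its other coefficients then give $\lambda_2=\lambda_1=\kappa$ and $\kappa^2=-c$. But now $(m+3)\kappa=0$, which contradicts $c\ne0$.

So $\rho$ is constant and $\omega_1=0$. Then $\kappa\lambda_1=-c$ by (2), and also $\lambda_1\lambda_2=-c$. Hence $\lambda_2=\kappa$ and $r\lambda_1=-(m-r+3)\kappa$. Multiplying by $\lambda_1$ gives $r\lambda_1^2=(m-r+3)c$, so $q=c(m+3)/r$. This contradicts the choice of $p_*$, and Theorem B is proved. ∎

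## 5. Proof of Theorem A

Let $N$ be a local unit normal, put $\varepsilon=\langle N,N\rangle=\pm1$, and let $A$ be the shape operator. The Codazzi and Gauss equations are $(\nabla_YA)Z=(\nabla_ZA)Y$ and
$$R(Z,Y)W=c(\langle Y,W\rangle Z-\langle Z,W\rangle Y)+\varepsilon(\langle AY,W\rangle AZ-\langle AZ,W\rangle AY).$$
For any function $f$,
$$\Delta(fN)=(\Delta f-\varepsilon f\operatorname{tr}A^2)N-2A\nabla f-f\nabla\operatorname{tr}A.$$
Put $\kappa=-\frac12\operatorname{tr}A$ and $\xi=\nabla\kappa$. Since $\mathbf H$ is a constant multiple of $\kappa N$, equation (1) is equivalent to
$$A\xi=\kappa\xi,\qquad \Delta\kappa=(\varepsilon\operatorname{tr}A^2-\mu)\kappa. \tag{10}$$
If $n=1$, the first equation gives $\kappa\nabla\kappa=0$ and we are done. So assume $n\ge2$.

Define self-adjoint operators by $SY=\nabla_Y\xi$ and $\Theta Y=\langle Y,\xi\rangle\xi$. Differentiating $A\xi=\kappa\xi$ and using the Codazzi equation gives
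$$\nabla_\xi A=\Theta-(A-\kappa)S. \tag{11}$$
Taking adjoints shows that $AS=SA$.

Suppose that $\xi\not\equiv0$. Then there is a nonempty open set on which either $\langle\xi,\xi\rangle$ never vanishes, or $\xi$ is nonzero and null. We exclude both cases.

### 5.1. Non-null gradient

Shrink the open set so that the algebraic multiplicity $k$ of the eigenvalue $\kappa$ is constant. The projection $\Pi$ onto its generalized eigenspace is then smooth, and it commutes with $A$ and $S$.

Differentiate $\operatorname{tr}(\Pi A)=k\kappa$ along $\xi$. The term $\operatorname{tr}((\nabla_\xi\Pi)A)$ vanishes, because $\nabla_\xi\Pi$ is off-diagonal for the splitting defined by $\Pi$. The operator $\Pi(A-\kappa)S$ is nilpotent, so it has trace zero. Thus (11) gives
$$k\langle\xi,\xi\rangle=\operatorname{tr}(\Pi\Theta)=\langle\xi,\xi\rangle,$$
and $k=1$. Since $S$ commutes with $A$, the vector $S\xi$ is proportional to $\xi$. Hence the unit field $e=\xi/\sqrt{|\langle\xi,\xi\rangle|}$ is geodesic.

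Put $\eta=\langle e,e\rangle$. On $e^\perp$, let $A_1$ be the restriction of $A$, and let $B=-\nabla e$. The operator $B$ is a multiple of $S|_{e^\perp}$, so it commutes with $A_1$. In a parallel frame along an integral curve of $e$, equation (11) and the Riccati equation $B'=B^2+R(\cdot,e)e$ read
$$A_1'=(A_1-\kappa)B,\qquad B'=B^2+\eta\varepsilon\kappa A_1+\eta c.$$
Moreover, $\operatorname{tr}A_1=-3\kappa$, and (10) gives
$$\kappa''-(\operatorname{tr}B)\kappa'=\big(\eta\varepsilon(\kappa^2+\operatorname{tr}A_1^2)-\eta\mu\big)\kappa.$$

Choose a complex basis in which $A_1(0)$ and $B(0)$ are both upper triangular. By uniqueness for the matrix ODE, they remain upper triangular. Multiply $\kappa$ and the diagonal entries of $A_1$ by $\sqrt{\eta\varepsilon}$. Together with the diagonal entries of $B$, these functions solve (2)–(3) with $m=n-1$ and constants $\eta c$, $\eta\mu$.

Theorem B now says that $\kappa$ is constant along the curve. This contradicts $e(\kappa)=\langle e,\xi\rangle\ne0$.

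### 5.2. Null gradient

Shrink the open set so that $\kappa\ne0$. We have $S\xi=\frac12\nabla\langle\xi,\xi\rangle=0$. So the integral curves of $\xi$ are geodesics, and $\kappa$ is constant along each of them. The Gauss equation gives
$$R(Z,Y)\xi=(c+\varepsilon\kappa A)\big(\langle Y,\xi\rangle Z-\langle Z,\xi\rangle Y\big), \tag{12}$$
and therefore $\nabla_\xi S=-S^2+(c+\varepsilon\kappa^2)\Theta$.

*Step 1: $S$ is nilpotent.* Along an integral curve of $\xi$, pass to the quotient $TM/\mathbb R\xi$, on which $\Theta$ induces zero. The induced operators satisfy $S'=-S^2$ and $(A-\kappa)'=-(A-\kappa)S$. Triangularizing their initial values simultaneously, we find that the eigenvalues of $S$ and $A-\kappa$ are
$$\frac{s_j}{1+ts_j}\quad\text{and}\quad\frac{d_j}{1+ts_j}\qquad(1\le j\le n),$$
for complex constants $s_j,d_j$. Here we include the pair $(0,0)$ belonging to $\xi$.

The sum $\sum d_j/(1+ts_j)=-(n+2)\kappa$ is constant. So (10) gives an identity of rational functions
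$$\sum_j\frac{s_j}{1+ts_j}=\text{const}+\varepsilon\kappa\sum_j\frac{d_j^2}{(1+ts_j)^2}.$$
All residues of the right side vanish. If some $s_j\ne0$, the left side has a positive integer residue at $-1/s_j$. Hence all $s_j$ vanish, and $S$ is nilpotent. In particular $\Delta\kappa=0$, so $\varepsilon\operatorname{tr}A^2=\mu$.

*Step 2: two traces vanish.* Shrink the open set again so that the Jordan type of $S$ is constant. In a parallel frame along any curve, $S$ stays in one conjugacy class. Hence at each point $\nabla_YS=[C,S]$ for some endomorphism $C$, and
$$\operatorname{tr}(A\nabla_YS)=\operatorname{tr}(C[S,A])=0.$$
Also $\operatorname{tr}(AS)=0$ identically, because $AS$ is nilpotent. Differentiating this gives $\operatorname{tr}(S\nabla_YA)=0$.

*Step 3: the divergence of $AS=SA$.* Write $(\operatorname{div}E)(Y)=\operatorname{tr}(Z\mapsto(\nabla_ZE)Y)$. We use Step 2, the Codazzi equation, the Ricci identity
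$$(\nabla_ZS)Y=(\nabla_YS)Z+R(Z,Y)\xi,$$
and the relations $\operatorname{tr}S=0$ and $(SY)(\operatorname{tr}A)=-2\langle Y,S\xi\rangle=0$. Together with (12), these give
$$\operatorname{div}(AS)(Y)=\operatorname{tr}\big(Z\mapsto AR(Z,Y)\xi\big)=\kappa\,(\mu-3c-\varepsilon\kappa^2)\langle Y,\xi\rangle,$$
$$\operatorname{div}(SA)(Y)=\operatorname{tr}\big(Z\mapsto R(Z,AY)\xi\big)=\kappa\,\big((n-1)c-3\varepsilon\kappa^2\big)\langle Y,\xi\rangle.$$
The left sides are equal, and $\kappa\xi\neq0$. Hence
$$2\varepsilon\kappa^2=(n+2)c-\mu$$
on an open set. So $\kappa$ is locally constant there, which contradicts $\xi\ne0$.

Both cases are impossible. Therefore $\nabla\kappa=0$ everywhere, and $M$ has constant mean curvature. ∎
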